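\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ad}{\operatorname{ad}}
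\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}

\begin{document}
\numberwithin{equation}{section}
\setcounter{tocdepth}{1}
\title{A Stone--von Neumann theorem for spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_1,X_2$ be quasi-affine homogeneous spherical varieties, with connected generic Borel stabilizers, for a reductive group over a local field of characteristic zero. We prove that if $T^*X_1$ and $T^*X_2$ are birational as Hamiltonian spaces, then $L^2(X_1)$ and $L^2(X_2)$ are equivalent representations. Explicit Euclidean Fourier transforms carry both to parabolic inductions of one and the same Whittaker-induced model. We find a complete set of birational invariants over an algebraically closed field. As a consequence, after a finite extension of the base field, every such variety has a unitary Fourier transform to its Chevalley dual.
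\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks when two spherical varieties of a reductive group $G$ carry the same unitary representation, and how to pass from one to the other without a spectral decomposition. We show that it is enough for their cotangent bundles to be birational.

The question comes from the theory of $L$-functions. Braverman and Kazhdan \cite{BK1}, Ng\^o \cite{Ngo} and Sakellaridis \cite{SaRS} have proposed that an affine spherical variety $X$ should have a basic function, a Fourier transform and a Poisson summation formula. The target of the transform should be $X^\vee$, the same variety with the action twisted by a Chevalley involution \cite[\S1.2]{SaICM}. In \cite{SaInv}, Sakellaridis computed the generating functions of unramified $L$-factors on a class of affine or Whittaker-induced varieties, partly with a non-spectral Fourier transform in view. Beyond vector bundles, such transforms have been constructed one family at a time: for $[P,P]\backslash G$ in \cite{BK2}, for triples of quadratic spaces in \cite{GHL}, and by spectral methods for reductive monoids (see \cite{HY}) and for the family of \cite{GGH}.

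A second source of equivalences is the unfolding of Rankin--Selberg integrals. Sakellaridis and Venkatesh \cite[\S9.5]{SV} showed that a step of unfolding is an isometry of $L^2$-spaces, and carried out the process in examples; a recent case is \cite{Mu}. This leaves open how to choose the steps, whether the outcome depends on the choices, and which varieties have the same outcome.

Our main result, Theorem \ref{main}, treats both kinds of equivalence together. Let $X_1,X_2$ be quasi-affine homogeneous spherical varieties over a field $k$ of characteristic zero, with rational points and connected generic Borel stabilizers. They may be twisted by additive characters. Suppose that $T^*X_1$ and $T^*X_2$ are birational as Hamiltonian $G$-spaces. Then
$$L^2(X_1(F))\simeq L^2(X_2(F))$$
for every local field $F\supset k$, archimedean or not. More precisely, both varieties unfold to parabolic inductions of the same Whittaker-induced model of a Levi subgroup $L$. When $L=G$, the equivalence is a finite composition of Euclidean Fourier transforms. The group need not be split, and the varieties need not be wavefront or affine. We think of this as a Stone--von Neumann theorem: the quantization does not depend on the polarization, even one that is only defined generically.

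The hypothesis can be tested by discrete invariants. Theorem \ref{classification} says that over $\bar k$ the birational class of $T^*X$ is determined by its generic stabilizer, its little Weyl group, and a finite set of ``odd'' hyperplanes. A Chevalley involution preserves these data. Hence $L^2(X)\simeq L^2(X^\vee)$ for every $X$ as above, after a finite extension of $k$ (Corollary \ref{dual}).

The proof has two parts. Sections \ref{sec:unfolding} and \ref{sec:existence} produce a standard model inside each birational class. The elementary step is a form of the one in \cite{SV}. The steps are chosen by deforming Whittaker pairs, a technique of Gomez, Gourevitch and Sahi \cite{GGS}; our procedure is modelled on the reduction algorithm for Fourier coefficients in \cite{GGKPS}. Sections \ref{sec:generic}--\ref{sec:Fourier} prove that the standard model is essentially unique. By the work of Knop \cite{Kn94,Kn96}, the moment map is generically a torsor under a torus. We show that the invariant divisors of a standard model are components of N\'eron models of this torsor, and we use the Poisson bracket to locate them. The remaining freedom consists of translations by classical limits of $\gamma$-factors. These are the Euler sections that Teleman used to construct Coulomb branches \cite{Te1,Te2}. The classification may be compared with Knop's theorem on compact multiplicity free Hamiltonian manifolds \cite{Kn11}.

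All our results are local. We do not construct Schwartz spaces on singular varieties or prove a Poisson summation formula. When two different parabolic subgroups with Levi $L$ occur, we compare the inductions by the usual abstract equivalence.

\section{Assumptions and standard models}\label{sec:assumptions}

Let $G$ be a connected reductive group over a field $k$ of characteristic zero. Groups act on the right. Subgroups, characters and maps are defined over $k$ unless we say otherwise, but Borel subgroups are taken over $\bar k$. We identify $\fg^*$ with $\fg$ by an invariant nondegenerate symmetric form $\langle\ ,\ \rangle$. A rational cocharacter $s$, viewed as an element of $\fg$, has eigenspaces $\fg^s_j$ and defines a parabolic subgroup $P^s=L^sU^s$ with Lie algebra $\fg^s_{\ge0}$. We put $U^s_{\ge2}=\exp\fg^s_{\ge2}$.

A \emph{model} is a homogeneous spherical $G$-variety $X$ with $X(k)\neq\emptyset$, together with a $G$-equivariant $\Ga$-torsor. A base point gives a stabilizer $R$ and a homomorphism $\psi:R\to\Ga$, and we write $X=(R,\psi)\backslash G$. We change base points freely, and denote the differential of $\psi$ by the same letter. The model is \emph{untwisted} if $\psi=0$. Its cotangent bundle is
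$$T^*X=\Xi\times^RG,\qquad \Xi=\{\xi\in\fg^*:\ \xi|_\fr=\psi\},$$
with the symplectic form induced by $d\langle\xi,dg\,g^{-1}\rangle$ and the moment map $\mu(\xi,g)=g^{-1}\xi g$. Two such spaces are \emph{birational} if there is a $G$-equivariant birational map between them that preserves the symplectic forms and the moment maps.

Let $F\supset k$ be a local field with a nontrivial additive character $\mathbf e$. The torsor defines a Hermitian line bundle on $X(F)$. We write $L^2(X)$ for the square-integrable half-densities with values in this bundle. If $F$ is non-archimedean, $\cS(X)$ is the subspace of smooth, compactly supported ones. All $G(F)$-orbits in $X(F)$ are included.

We recall the local structure theorem \cite[Th\'eor\`eme 3.5]{BLV}. Over $\bar k$, choose a Borel subgroup $B$ whose open orbit $X^\circ$ contains the base point, and let $P(X)$ be the stabilizer of $X^\circ$. Then $L_0=R\cap P(X)$ lies between a Levi subgroup $L(X)$ of $P(X)$ and its derived group. The torus $A_X=L(X)/L_0$ has dimension $\rk X$, and we denote its cocharacter lattice by $\Lambda_X$. We also use the following facts from \cite{Ti}. A spherical variety has finitely many $B$-orbits, and their ranks are at most its own. If it is normal, its non-open $G$-orbits are spherical of strictly smaller rank.

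The main theorems assume the following conditions, both of which also occur in \cite{SaInv}:
\begin{itemize}
\item[(Q)] $X$ is quasi-affine;
\item[(C)] the stabilizer in $B$ of a point of $X^\circ$ is connected.
\end{itemize}
Condition (C) forces $R$ to be connected. Indeed, the preimage of $X^\circ$ in $R^\circ\backslash G$ is a single $B$-orbit, so $B\cap R$ meets every component of $R$.

Let $L$ be a connected reductive group and $(e,h,f)$ an $\mathfrak{sl}_2$-triple in $\fl$, possibly zero. Write $\fl_j=\fl^h_j$. The form $\langle f,[x,y]\rangle$ is symplectic on $\fl_1$. Let $M\subset L$ be a reductive subgroup centralizing the triple, and let $I\subset\fl_1$ be an $M$-stable isotropic subspace. Put
\begin{equation}\label{XL}
X_L=\big(M\ltimes\exp(I\oplus\fl_{\ge2}),\ \langle f,\cdot\rangle\big)\backslash L.
\end{equation}

\begin{definition}
A model of the form \eqref{XL} is \emph{elliptic} if:
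\begin{itemize}
\item[(E1)] every cocharacter of $L$ centralizing $M$ and the triple is central;
\item[(E2)] $I$ is maximal among the $M$-stable isotropic subspaces of $\fl_1$.
\end{itemize}
A $G$-model is \emph{standard} if it is $X_L\times^QG$, where $Q=LU_Q$ is a parabolic subgroup, $X_L$ is elliptic, and $U_Q$ acts trivially on $X_L$ and its torsor.
\end{definition}

In (E1) one may replace the triple by $f$, since in $Z_L(M)$ the centralizer of the triple is a Levi factor of the centralizer of $f$.

\begin{example}
The Whittaker model is elliptic, with $f$ principal and $M=1$. So are the Shalika model of $\GL_{2n}$, and a reductive group $H$ under $H\times H$. The variety $\Gm\backslash\PGL_2$ is not elliptic.
\end{example}

\begin{lemma}\label{slice}
Let $X_L$ be elliptic and $\cN=T^*X_L$.
\begin{enumerate}
\item We have $\cN\simeq\Sigma\times^ML$ for a representation $\Sigma$ of $M$. The origin $m_0\in\Sigma$ has moment $f$. In particular, $\cN$ is smooth and affine, and $m_0L\simeq M\backslash L$ is a closed orbit.
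\item The symplectic normal space to this orbit at $m_0$ is $I^\perp/I$.
\item Suppose that $M$ is connected, and let $Z_M$ be its maximal split central torus. Then $Z_M$ acts trivially on $\cN$. An equivariant line bundle on a dense invariant open subset of $\cN$ is equivariantly trivial if $Z_M$ acts trivially on it.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\fv=I\oplus\fl_{\ge2}$ and $\fr=\mathfrak m\oplus\fv$, so that $\Xi=f+\fr^\perp$ and $\fr^\perp\subset\fl_{\ge-1}$. Let $\Sigma$ be a complement to $[\fv,f]$ in $\fr^\perp$ which is stable under $M$ and $h$. The action map $(f+\Sigma)\times\exp\fv\to\Xi$ induces an isomorphism of tangent spaces at $(f,1)$. It is equivariant for the contracting $\Gm$-actions given by $\tau^2\operatorname{Ad}h(\tau)$ on $\Xi$ and $\operatorname{Ad}h(\tau)$ on $\fv$. So it is an isomorphism, as in \cite[Lemma 2.1]{GG}. This proves (1).

The kernel of $d\mu$ at $m_0$ is $\{x\in\fl:\langle f,[x,\fr]\rangle=0\}/\fr$. Its intersection with the tangent space of the orbit is the image of the centralizer $\fl_f$. In the symplectic space $\fl/\fl_f$, the orthogonal of $I\oplus\fl_{\ge2}$ is $I^\perp\oplus\fl_{\ge2}$. This proves (2).

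By (E1), $Z_M$ is central in $L$, so it acts trivially on $\cN$. An equivariant line bundle on an invariant open subset extends to the smooth variety $\cN$. By (1) the extension is given by a character of $M$, and a $k$-character of $M$ that is trivial on $Z_M$ is trivial.
\end{proof}

\section{Definition: unfolding}\label{sec:unfolding}

Let $X=(R,\psi)\backslash G$ be a model. Call a unipotent subgroup $V\subset G$ \emph{admissible} if $R$ normalizes $V$ and $[V,V]\subset\ker\psi$. Then $\bar V=V/(V\cap R)$ is a vector group, and
$$E=\{\chi\in\Hom(V,\Ga):\ \chi=\psi\text{ on }V\cap R\}$$
is an affine space under $\bar V^*$. The group $RV$ acts on $E$ by $\chi^g(v)=\chi(gvg^{-1})$. The function $(\chi,vr)\mapsto\chi(v)+\psi(r)$ is a cocycle for this action. It defines an equivariant $\Ga$-torsor on
$$\hat X=E\times^{RV}G.$$
Both $X$ and $\hat X$ are affine bundles over $Z=RV\backslash G$.

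\begin{lemma}\label{spherical}
The variety $\hat X$ is spherical, of the same rank as $X$. If $X$ satisfies (C), so does the open orbit of $\hat X$.
\end{lemma}

\begin{proof}
Work over $\bar k$, and let $z\in Z^\circ$. Its stabilizer $H$ in $P(Z)$ is reductive, and $B_z^\circ$ is a Borel subgroup of $H^\circ$. Being reductive, $H$ has fixed points in the fibers of $X$ and $\hat X$ over $z$. These fibers are therefore dual representations of $H$. The first has an open $B_z^\circ$-orbit. There is an automorphism of $H^\circ$ which preserves $B_z^\circ$ and takes every representation to its dual. So the second also has an open $B_z^\circ$-orbit, with an isomorphic stabilizer. This gives sphericity and the rank. Under (C) the group $B_z$ is connected, since the stabilizer of a point in the open orbit of the fiber meets all its components. The two generic stabilizers in $B$ are then isomorphic.
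\end{proof}

\begin{definition}
The open $G$-orbit $X'\subset\hat X$ is an \emph{elementary unfolding} of $X$. Explicitly, for $\chi\in E(k)$ in the open $R$-orbit,
$$X'=(R_\chi V,\psi')\backslash G,\qquad\psi'(vr)=\chi(v)+\psi(r).$$
We say that $X$ \emph{unfolds} to any model obtained from it by finitely many elementary unfoldings.
\end{definition}

\begin{proposition}\label{step}
Let $X'$ be an elementary unfolding of $X$.
\begin{enumerate}
\item Fourier transform along the fibers over $Z$ is a $G(F)$-equivariant unitary isomorphism $L^2(X)\simeq L^2(X')$. For non-archimedean $F$ it identifies $\cS(X)$ with $\cS(\hat X)\supset\cS(X')$.
\item $T^*X'$ is a dense open Hamiltonian subspace of $T^*X$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Every point of $Z(F)$ lifts to $X(F)$, and $V$ transports to an admissible $F$-subgroup at each point of $X(F)$. So it is enough to treat the $G(F)$-orbit of the base point. There, $L^2(X)$ is induced from the representation of $(RV)(F)$ on functions $\varphi$ on $V(F)$ satisfying $\varphi(bv)=\mathbf e(\psi(b))\varphi(v)$ for $b\in(V\cap R)(F)$. Set
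$$\hat\varphi(\chi)=\int_{\bar V(F)}\varphi(v)\,\mathbf e(-\chi(v))\,dv,\qquad\chi\in E(F).$$
After a choice of origin in $E$, this is the Euclidean Fourier transform. It is canonical and unitary on half-densities. It turns the action of $v\in V(F)$ into multiplication by $\mathbf e(\chi(v))$, and that of $r\in R(F)$ into $\mathbf e(\psi(r))$ times pull-back by $\chi\mapsto\chi^r$. This is the action given by our cocycle. Now induce to $G(F)$, and note that $X'(F)$ has full measure in $\hat X(F)$.

(2) Restriction to $\fv$ is an $R$-equivariant surjection $\Xi\to E$. The preimage of the open orbit gives the dense open subset $\Xi_0\times^{R_\chi}G$ of $T^*X$, where
$$\Xi_0=\{\xi:\ \xi|_\fr=\psi,\ \xi|_\fv=\chi\}.$$
Since the orbit is open, the pairing $\chi([x,y])$ between $\fv/(\fv\cap\fr)$ and $\fr/\fr_\chi$ is perfect. So $\bar V$ acts simply transitively on the linear forms on $\fr+\fv$ that extend $\psi'$. It follows that $T^*X'=\Xi_0\times^{R_\chi}G$ as well. The two symplectic forms and moment maps are given by the same formulas on $\Xi_0\times G$.
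\end{proof}

\begin{example}\label{linear}
Take $R=\GL_n\times\GL_n\subset\GL_{2n}$ and $\psi=0$, and let $V$ be the upper right block. Then $E$ is a space of $n\times n$ matrices, the invertible ones form the open orbit, and $X'$ is the Shalika model.
\end{example}

\begin{lemma}\label{exchange}
Two elliptic models with the same triple and the same group $M$ are elementary unfoldings of one another.
\end{lemma}

\begin{proof}
Let $I,I'$ be their isotropic subspaces. The subspace $I+(I'\cap I^\perp)$ is $M$-stable and isotropic, so $I'\cap I^\perp\subset I$ by (E2). The same holds with $I,I'$ interchanged. Thus $I/(I\cap I')$ and $I'/(I\cap I')$ are in perfect duality. Take $V=\exp(I'\oplus\fl_{\ge2})$ and $\chi=\langle f,\cdot\rangle$. Then $\exp I$ moves $\chi$ to every point of $E$, and $R_\chi V=MV$.
\end{proof}

\section{Existence of a standard unfolding}\label{sec:existence}

A \emph{Whittaker pair} $(s,f)$ consists of a rational cocharacter $s$ and an element $f\in\fg^s_{-2}$. We say that $(R,\psi)$ is \emph{adapted} to $(s,f)$ if
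$$U^s_{\ge2}\subset R\subset P^s\quad\text{and}\quad\psi=\langle f,\cdot\rangle\text{ on }\fg^s_{\ge2}.$$
In that case $\psi$ vanishes on $\fg^s_{>2}$, and the image $\bar R$ of $R$ in $L^s$ fixes $f$. Every model is adapted to $(0,0)$. We call a model \emph{induced} if $R\subset P$ and $U_P\subset\ker\psi$ for some proper parabolic subgroup $P$.

\begin{lemma}\label{ray}
Let $z$ be a noncentral rational cocharacter centralizing a triple $(e,h,f)$, and put $s_\tau=h+\tau z$. Suppose that $X$ is adapted to $(s_{\tau_0},f)$ with $\tau_0\ge0$. If $\tau_0=0$, suppose also that $\bar R\subset P^z$. Then $X$ unfolds to a model that is either induced, or adapted to a pair $(s',f')$ in which the orbit of $f'$ has larger dimension than that of $f$.
\end{lemma}

\begin{proof}
If $\tau_0>0$, the inclusion $\bar R\subset P^z$ is automatic. Indeed, the centralizer of $f$ lies in $P^{-h}$, and $-h$ and $z$ define the same parabolic subgroup of $L^{s_{\tau_0}}$.

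Call $\tau$ critical if $s_\tau$ has eigenvalue $0$ or $2$ on a joint eigenspace of $h$ and $z$ on which $z\ne0$. There are finitely many critical values. Let $\tau_1\le\infty$ be the first one after $\tau_0$. For $\tau_0<\tau<\tau_1$ we have
$$P^{s_\tau}=(P^z\cap L^{s_{\tau_0}})U^{s_{\tau_0}}\supset R,\qquad\fg^{s_\tau}_{\ge2}\subset\fg^{s_{\tau_0}}_{\ge2}.$$
So $X$ is adapted to $(s_\tau,f)$. If $\tau_1=\infty$, then for large $\tau$ we have $P^{s_\tau}\subset P^z$ and $\fg^z_{>0}\subset\fg^{s_\tau}_{>2}$, and $X$ is induced.

Otherwise put $s=s_{\tau_1}$. Letting $\tau$ increase to $\tau_1$, we see that $R\subset P^s$, and that $\fr$ contains
$$\fg^s_{>2}\oplus(\fg^s_2\cap\fg^z_{\le0}),$$
with $\psi=\langle f,\cdot\rangle$ on this space. Hence $V=U^s_{\ge2}$ is admissible. The resulting unfolding is adapted to $(s,f+n)$ for some $n\in\fg^s_{-2}\cap\fg^z_{<0}$.

The $h$-weights of $n$ are at least $-1$. For $j\ge-1$ we have
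$$\fg^h_j=[f,\fg^h_{j+2}]\oplus(\fg_e\cap\fg^h_j),$$
compatibly with the grading by $s$. Conjugating successively, for increasing $j$, by elements of $\exp(\fg^s_0\cap\fg^h_{j+2})$, we may assume that $n\in\fg_e$. If now $n\neq0$, then $f+n$ is a point other than $f$ of the Slodowy slice at $f$, so its orbit has larger dimension. If $n=0$, we repeat the argument starting from $\tau_1$.
\end{proof}

\begin{theorem}\label{existence}
Every model unfolds to a standard one.
\end{theorem}

\begin{proof}
We use induction on $\dim G$. Suppose first that $X$ unfolds to a model induced from $P$. The inducing model of the Levi subgroup is spherical, so it unfolds to a standard one. Replacing each admissible subgroup $V$ of the Levi by $VU_P$ completes the unfolding of $X$.

Suppose now that no unfolding of $X$ is induced. Among the unfoldings $(R,\psi)$ of $X$ and the pairs $(s,f)$ to which they are adapted, choose one where the orbit of $f$ has maximal dimension. Subject to this, let $\dim(R\cap U^s)$ be maximal. Complete $f$ to a triple with $h\in\fg^s_0$ and $e\in\fg^s_2$. The rational cocharacter $s-h$ centralizes the triple, so it is central by Lemma \ref{ray}. We may therefore take $s=h$.

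The group $\bar R$ lies in the reductive centralizer $C$ of the triple. By Lemma \ref{ray} again,
\begin{equation}\label{noz}
\bar R\not\subset P^z\ \text{ for every cocharacter $z$ of $C$ that is noncentral in $G$.}
\end{equation}
This forces $\bar R$ to be reductive. Otherwise, by \cite[Proposition 3.1]{BT}, it normalizes a proper $k$-parabolic subgroup of $C^\circ$. Choose a Levi $k$-subgroup of that parabolic, and let $z$ be the sum of the coroots of its unipotent radical. The normalizer of the parabolic in $C$ is then contained in $P^z$, contradicting \eqref{noz}.

Levi factors of $\bar R\ltimes U^h$ are conjugate under $U^h(k)$, and such a conjugation preserves adaptedness. So we may assume that
$$R=M\ltimes\exp(I\oplus\fg^h_{\ge2}),\qquad M=\bar R,\quad I\subset\fg^h_1.$$
The subspace $I$ is isotropic because $\psi$ vanishes on commutators. The $M$-invariant linear form $\psi|_I$ equals $\langle f,[y,\cdot]\rangle$ for an $M$-fixed $y\in\fg^h_1$. Conjugation by $\exp(\pm y)$ makes it zero, so the model has the form \eqref{XL}. Condition (E1) follows from \eqref{noz}. If $I'\supsetneq I$ were $M$-stable and isotropic, then $\exp(I'\oplus\fg^h_{\ge2})$ would be admissible. The unfolding along it would be adapted to $(h,f)$ and have a larger intersection with $U^h$. So (E2) holds too.
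\end{proof}

By Lemma \ref{spherical}, the group $M$ in a standard unfolding is connected whenever $X$ satisfies (C).

\section{The generic part of the cotangent bundle}\label{sec:generic}

From now until the end of section \ref{sec:Fourier}, $X$ satisfies (Q) and (C). We recall Knop's description of the generic part of $T^*X$ \cite{Kn94}, in a form that allows a twist.

Work first over $\bar k$, and regard $\fa_X^*$ as a subspace of the center of $\fl(X)$. By (Q) and \cite[Lemma 3.1]{Kn94}, the points of a dense open subset $\fa^\circ\subset\fa_X^*$ have centralizer $L(X)$. Put $U=U_{P(X)}$. Since $L_0$ is reductive, the $\Ga$-torsor is $P(X)$-equivariantly trivial over $X^\circ\simeq A_X\times U$. The covectors on $X^\circ$ that vanish along the $U$-orbits form $T^*A_X\times U$. Those lying over $\xi\in\fa^\circ$ have moment in $\xi+\fu$, which is a free $U$-orbit. So each of their $U$-orbits has exactly one point with moment $\xi$. These points form an $L(X)$-stable symplectic subvariety
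$$\cC\simeq A_X\times\fa^\circ\subset T^*A_X.$$

For dimension reasons, $\cC$ is open in the symplectic cross-section, that is, in the set of points whose moment lies in $\fl(X)$ and acts invertibly on $\fg/\fl(X)$. Let $N_X$ be the subgroup of $N_G(L(X))$ that preserves the component containing $\cC$. The finite group $W_X=N_X/L(X)$ acts faithfully on $A_X$ and on $\fa_X^*$. After shrinking $\fa^\circ$, the subvariety $\cC$ is $N_X$-stable, and
\begin{equation}\label{genericpart}
\cC\times^{N_X}G\ \text{ is a dense open subset of }T^*X.
\end{equation}
For untwisted $X$, the group $W_X$ is the little Weyl group, and it is generated by reflections \cite{Kn90}.

The data $L_0$, $L(X)$, $N_X$ and the closure of $\cC$ are determined by the Hamiltonian space and one point $m\in\cC$. The $k$-points of $T^*X$ are dense, so we may conjugate the data to make $m$ rational. They are then defined over $k$. Up to conjugacy they are birational invariants, and we use the same notation for any unfolding of $X$.

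Let $\sigma$ be a Lagrangian rational section of the $A_X$-torsor $\cC\to\fa^\circ$ over $\bar k$. A cotangent fiber in $T^*A_X$ is one such section. For $n\in N_X$ with image $w\in W_X$, define a rational map $c_n:\fa_X^*\dashrightarrow A_X$ by
$$\sigma(\xi)\,n=\sigma(\xi w)\,c_n(\xi).$$
A rational map $c$ to $A_X$ has an order $a\in\Lambda_X$ along each prime divisor $\{t=0\}$. If its graph is Lagrangian, then $\partial_\lambda\log\lambda'(c)$ is symmetric in the characters $\lambda,\lambda'$. Taking polar parts shows that $a$ is proportional to $dt$ along the divisor. So if $\theta\in\Lambda_X$ is primitive, viewed as a linear function on $\fa_X^*$, the order of $c_n$ along $\theta^\perp$ lies in $\ZZ\theta$.

\begin{definition}
A \emph{mirror} is the fixed hyperplane of a reflection in $W_X$. A hyperplane $\theta^\perp$, with $\theta\in\Lambda_X$ primitive, is \emph{odd} if it is not a mirror and some $n\in N_X(\bar k)$ sends $\theta$ to $-\theta$ and has $\ord_{\theta^\perp}c_n\notin2\ZZ\theta$. We write $\Theta_X$ for the finite set of odd hyperplanes.
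\end{definition}

A change of $\sigma$ changes such an order by an even multiple of $\theta$. Hence $\Theta_X$ is a birational invariant. The order is also the same for all $n$ that send $\theta$ to $-\theta$. Indeed, it defines a cocycle on the stabilizer of $\theta^\perp$ in $W_X$, and this cocycle vanishes on the finite group fixing $\theta$.

\begin{proposition}\label{levi}
Let $X_L\times^QG$ be a standard unfolding of $X$, and let $\cN=T^*X_L$. There is a dense $L$-stable open subset $\cN'\subset\cN$ such that $\cN'\times^LG$ is open in $T^*X$. If $m$ is chosen in $\cN'$, then $N_X\subset L$ and $\cC\times^{N_X}L$ is dense and open in $\cN$. Moreover, $L$ is the centralizer of the maximal split central torus of $N_X$.
\end{proposition}

\begin{proof}
The affine space $\Xi$ of the standard model is $\Xi_L+\fu_Q$. By Proposition \ref{step} and \eqref{genericpart}, its generic element $\eta+u$ is semisimple, hence $U_Q$-conjugate to $\eta$. Thus for generic $\eta\in\Xi_L$ the $U_Q$-orbit of $\eta$ is dense in $\eta+\fu_Q$, so $\ad\eta$ is invertible on $\fg/\fl$. Let $\cN'$ be the locus where the moment has this property. Then $\cN'\times^LG$ is open in the cotangent bundle.

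For $m\in\cN'$ we have $L(X)\subset L$. The image of $\cC$ in $L\backslash G$ is connected, and lies in the finite set of cosets $Lg$ with $L(X)\subset g^{-1}Lg$. Hence $\cC\subset\cN'$ and $N_X\subset L$. This gives the second assertion.

Let $Z_L\subset Z_N$ be the maximal split central tori of $L$ and $N_X$. Suppose that they differ. Choose a character $\nu$ of $N_X$ that is trivial on $Z_L$, and a cocharacter $\lambda$ of $Z_N$ with $\langle\nu,\lambda\rangle\ne0$. By Lemma \ref{slice}(3), the line bundle defined by $\nu$ on $\cC\times^{N_X}L$ is equivariantly trivial. So $\nu$ is trivial on the stabilizer $L_0$.

The action of $\lambda$ on $\cC$ defines a $\Gm$-action on $\cC\times^{N_X}L$ which commutes with $L$ and preserves $\mu$. Its Hamiltonian is a $W_X$-invariant linear function on $\fa_X^*$. This function is integral over $k[\fl]^L$, hence regular on $\cN$. So the action extends to the affine variety $\cN$.

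The action fixes all $L$-invariant functions, so it preserves the closed orbit $M\backslash L$. Replacing $\lambda$ by a multiple, we may assume that it acts there through a cocharacter $z$ of $Z_L(M)$. As $\mu$ is preserved, $z$ fixes $f$. By (E1), $z$ is central in $L$.

The quotient of our action by that of $z$ fixes the closed orbit pointwise. Its positive weight spaces in $T_{m_0}\cN$ span an $M$-stable isotropic subspace. That subspace is orthogonal to the orbit and meets it trivially, so it embeds in $I^\perp/I$. It is zero by (E2). The negative weights then vanish by duality, so the quotient action is trivial on $\cN$. Thus $\lambda$ and $z$ have the same image in $A_X$. This gives $\langle\nu,\lambda\rangle=\langle\nu,z\rangle=0$, a contradiction.
\end{proof}

\section{Invariant divisors and N\'eron models}\label{sec:divisors}

We keep the notation of Proposition \ref{levi}, and study the affine $L$-variety $\cN$. Put $r=\rk X$ and $d=\dim X_L$, so that $\dim L/L(X)=2d-2r$. Let $\fc=\fa_X^*/W_X$. Then $k(\cN)^L=k(\fc)$. Since $k[\fc]$ is integral over $k[\fl]^L$, there is a morphism $\pi:\cN\to\fc$.

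\begin{lemma}\label{divisors}
The map $\pi$ induces a bijection between the $L$-stable prime divisors $\Delta\subset\cN$ and the prime divisors $D\subset\fc$, all taken over $k$. Each $\Delta$ has ramification index one over its $D$, and $\dim\mu(\Delta)=2d-r-1$. Moreover, $k[\cN]^L=k[\fc]$.
\end{lemma}

\begin{proof}
We start with a dimension estimate over $\bar k$. Let $\mathfrak b\supset\mathfrak n$ be a Borel subalgebra of $\fl$ and its nilradical. Let $\mathbb O$ be an adjoint orbit and $\zeta\in\mathbb O\cap\mathfrak b$. Over each Borel orbit in $X_L$, the nonempty fibers of $\mu^{-1}(\zeta+\mathfrak n)$ are translates of conormal spaces. There are finitely many such orbits, so $\dim\mu^{-1}(\zeta+\mathfrak n)\le d$. By \cite[Theorem 3.3.7]{CG}, $\mathbb O\cap(\zeta+\mathfrak n)$ has dimension $\frac12\dim\mathbb O$. Therefore
\begin{equation}\label{estimate}
\dim\mu^{-1}(\mathbb O)\le d+\tfrac12\dim\mathbb O.
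\end{equation}
The orbits in the image of $\mu$ have dimension at most $2d-2r$, and each fiber of $\pi$ maps to finitely many of them. So the fibers of $\pi$ have dimension at most $2d-r$.

Let $\Delta$ be an $L$-stable prime divisor. By Lemma \ref{slice}(3), it is the divisor of a function $p\in k(\fc)$. So $\Delta$ does not dominate $\fc$, and by the bound on fibers it dominates a prime divisor $D$. Since $p$ vanishes to order one along $\Delta$, the ramification index is one and $p$ vanishes along $D$. Every divisor dominating $D$ thus lies in the zero locus of $p$, and equals $\Delta$.

Conversely, every $D$ is the zero set of a nonconstant element of $k[\fc]$, obtained as a norm from $\fa_X^*$. Its pull-back is a nonconstant polynomial on $\Sigma$. So it vanishes along an $L$-stable divisor, which must dominate $D$. It follows that an element of $k(\fc)$ that is regular on $\cN$ has no poles on $\fc$.

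Finally, the generic fiber of $\Delta\to D$ has dimension $2d-r$. By \eqref{estimate}, its moment image contains an orbit of dimension $2d-2r$. This gives the value of $\dim\mu(\Delta)$.
\end{proof}

The map $\cC\times^{N_X}L\to\fa^\circ\times^{N_X}L$ is a torsor under the torus $J$ over $k(\fc)$ obtained by twisting $A_X$ by $\fa_X^*\to\fc$. Thus
$$J(k(\fc))=A_X(\bar k(\fa_X^*))^{\cW},\qquad\cW=\operatorname{Gal}\big(\bar k(\fa_X^*)/k(\fc)\big)=W_X(\bar k)\rtimes\operatorname{Gal}(\bar k/k).$$
For $p\in k(\fc)$, the Hamiltonian vector field of $p$ is the infinitesimal action of $dp\in\operatorname{Lie}J$. Let $\cB$ be the normalization of $\overline{\mu(\cN)}$ in the function field of $\fa^\circ\times^{N_X}L$. We get morphisms $\cN\to\cB\to\fc$. The generic fiber of $\cN\to\cB$ is exactly our torsor. Otherwise the complement of the torsor, which is affine, would give an $L$-stable divisor dominating $\fc$.

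We compare $\cN$ with a horospherical boundary degeneration. Over $\bar k$, choose a parabolic subgroup $P\subset L$ with Levi $L(X)$, and put
$$X_\emptyset=L_0U_P\backslash L,\qquad\hat\cB=(\fa_X^*+\fu_P)\times^PL.$$
Then $T^*X_\emptyset\to\hat\cB$ is an $A_X$-torsor, and the cross-section of $T^*X_\emptyset$ is open in $T^*A_X$. So a Lagrangian section $\sigma$ identifies the $W_X$-cover $\cC\times^{L(X)}L$ birationally and symplectically with $T^*X_\emptyset$.

The variety $\hat\cB$ is proper over $\fl$. It therefore maps properly and birationally onto the normalization of $\cB$ in $\bar k(\hat\cB)$, an extension of $k(\cB)$ with Galois group $\cW$. Over each prime divisor $\tilde D$ of $\fa^*_{X,\bar k}$ lies a single prime divisor of $\hat\cB$. It follows that over each $D$ lies a single prime divisor $D_\cB\subset\cB$, and that its decomposition group at $\tilde D$ is the stabilizer $\cW_{\tilde D}$. By the dimension of $\mu(\Delta)$, the divisor $\Delta$ dominates $D_\cB$. So $D_\cB$ too has ramification index one over $D$.

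Fix $\tilde D=\{t=0\}$ over $D$, with $t$ an irreducible polynomial. Call $\tilde D$ \emph{linear} if we can take $t=\theta-c$, with $\theta\in\Lambda_X$ primitive and $c\in\bar k$; in that case we do so. If $\tilde D$ is not linear, put $\theta=0$. Mirrors are linear, with $c=0$.

Let $\cO$ be the strict henselization of the local ring of $\cB$ at $D_\cB$. Let $\mathcal K$ be its fraction field, and let $\Gamma$ be the absolute Galois group of $k(D_\cB)$. Put $\cO'=\cO[t]$, with fraction field $\mathcal K'$. There are two cases.
\begin{itemize}
\item If $\tilde D$ is not a mirror, then $\mathcal K'=\mathcal K$ and $J$ splits over $\mathcal K$. The group $\Gamma$ acts on $\Lambda_X$ through a surjection onto $\cW_{\tilde D}$. We put $s=1$.
\item If $\tilde D$ is the mirror of $s$, then $\mathcal K'/\mathcal K$ is a ramified quadratic extension with group $\langle s\rangle$, and $st=-t$.
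\end{itemize}

Let $\mathcal J$ be the N\'eron model, locally of finite type, of $J_{\mathcal K}$ \cite[\S10.1]{BLR}. It is the subscheme of $s$-fixed points in the Weil restriction of the N\'eron model of the split torus $J_{\mathcal K'}$, since that subscheme is smooth and has the mapping property. In particular $\operatorname{Lie}\mathcal J=(\fa_X\otimes\cO')^s$. The order in $t$ maps the component group of $\mathcal J$ to $\Lambda_X^s$, with kernel $\pi_0(A_X^s)$. For a mirror, $A_X=(A_X^s)^\circ\,\theta(\Gm)$, so this kernel is generated by $\theta(-1)$.

The scheme $\cN_\cO=\cN\times_\cB\operatorname{Spec}\cO$ is regular and affine, with nonempty reduced special fiber. By Hensel's lemma it has a section through each special component. So our torsor is trivial over $\mathcal K$. Identify it with $J_{\mathcal K}$, and let $\Pi$ be the set of valuations of its function field given by the special components of $\mathcal J$. This set does not depend on the identification. It is a torsor under the component group, and $\Gamma$ acts on it compatibly.

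A local trivialization of $T^*X_\emptyset\to\hat\cB$ at the divisor over $\tilde D$ gives eigenfunctions $u_\lambda$, indexed by the characters $\lambda$ of $A_X$. We define the \emph{position} $a(v)\in\Lambda_X$ of $v\in\Pi$ by
$$\langle a(v),\lambda\rangle=\ord_tu_\lambda(x),$$
where $x$ is any $\mathcal K$-point of the torsor that specializes to the component $v$. If $\tilde D$ is not a mirror, $a:\Pi\to\Lambda_X$ is a bijection.

\begin{proposition}\label{position}
The special components of $\cN_\cO$ form a single $\Gamma$-orbit $O\subset\Pi$, and $a(O)\subset\ZZ\theta$.
\end{proposition}

\begin{proof}
By the mapping property, the smooth locus of $\cN_\cO$ maps to $\mathcal J$. Let $p_1,\dots,p_r$ be \'etale coordinates on $\fc$ at the generic point of $D$. Their differentials form a basis of $(\fa_X\otimes\cO')^s$. At a mirror one sees this by comparing with the coordinates given by $t^2$ and $s$-invariant linear functions. The Hamiltonian vector fields of the $p_j$ are regular on $\cN_\cO$ and map to this basis of invariant vector fields. So the map to $\mathcal J$ is \'etale. It is also birational, so each special component of $\cN_\cO$ defines a valuation in $\Pi$. The group $\Gamma$ is transitive on these components because $\Delta$ is irreducible.

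Let $v\in O$, with valuation ring $\cO_v$, position $a$, and a point $x$ specializing to it. The Poisson bracket extends uniquely to algebraic extensions of $k(\cN)$. It preserves $\cO_v$, which is a localization of an ind-\'etale $k[\cN]$-algebra. The functions $u_\lambda/u_\lambda(x)$ are the characters of the torsor with origin $x$, so they are units of $\cO_v[t]$. Hence so are the functions
$$y_\lambda=t^{-\langle a,\lambda\rangle}u_\lambda.$$
On $T^*X_\emptyset$ we have $\{t,u_\lambda\}=(\partial_\lambda t)u_\lambda$, for a suitable sign convention. Therefore
\begin{equation}\label{bracket}
\frac{\{y_\lambda,y_{\lambda'}\}}{y_\lambda y_{\lambda'}}
=\frac{\{u_\lambda,u_{\lambda'}\}}{u_\lambda u_{\lambda'}}
-\frac{\langle a,\lambda\rangle\,\partial_{\lambda'}t-\langle a,\lambda'\rangle\,\partial_\lambda t}{t}.
\end{equation}
The first term on the right is $A_X$-invariant and regular on $T^*X_\emptyset$ at the divisor over $\tilde D$. So it belongs to $\cO'$.

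If $\tilde D$ is not a mirror, the left side of \eqref{bracket} lies in $\cO_v$. So $t$ divides the last numerator, which must vanish because its degree is smaller than that of $t$. Thus $a\wedge dt=0$. If $a\ne0$, then $t$ is an irreducible polynomial in the linear function $a$. So $\tilde D$ is linear and $a\in\ZZ\theta$.

If $\tilde D$ is a mirror, take $\lambda$ with $\langle\theta,\lambda\rangle=0$. Then $\lambda$ is $s$-invariant, so $u_\lambda/u_\lambda(x)\in\cO_v$. Hence $y_\lambda=p+tq$, where $p,q\in\cO_v$ are $\cO$-multiples of this function. Both commute with $t$. So the derivations $\{p,\cdot\}$ and $\{q,\cdot\}$ preserve $\cO_v[t]$. Also $\{t,y_{\lambda'}\}=\langle\theta,\lambda'\rangle y_{\lambda'}$. The left side of \eqref{bracket} is therefore in $\cO_v[t]$, and we get $\langle a,\lambda\rangle\langle\theta,\lambda'\rangle=0$ for all $\lambda'$. So $a$ is orthogonal to every $\lambda\in\theta^\perp$, as claimed.
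\end{proof}

Put $\ell=a^{-1}(\ZZ\theta)\subset\Pi$. Say that a linear divisor is \emph{flipped} if $wt=-t$ for some $w\in\cW$.

\begin{proposition}\label{cases}
The orbit $O$ is as follows.
\begin{enumerate}
\item If $\tilde D$ is not linear, then $O=\ell$ is a point.
\item If $\tilde D$ is linear and not flipped, then $O$ is a point of the line $\ell\simeq\ZZ\theta$.
\item If $\tilde D$ is flipped and not a mirror, then $\Gamma$ acts on $\ell$ through a reflection $a\mapsto j\theta-a$. For even $j$, $O$ is its fixed point. For odd $j$, $O$ is the pair of adjacent points that it interchanges.
\item If $\tilde D$ is a mirror, then $a$ is constant on $\ell$. The set $\ell$ has at most two elements, and $\theta(-1)$ permutes them transitively.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is immediate. In (2) and (3), the line $\ell$ is $\Gamma$-stable because it contains the orbit $O$ and its direction is preserved. The group acts on it with finite orbits, so no element acts by a nonzero translation. Thus the action is trivial in (2), and is through a single reflection in (3).

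Suppose that $O=\{v,v'\}$ with $a(v')-a(v)=n\theta$ and $n>0$. By normality, the coordinate ring of $\cN_\cO$ consists of the Laurent polynomials on the generic fiber that are integral for $v$ and $v'$. In suitable coordinates it is
$$\cO[x,y,z_2^{\pm1},\dots,z_r^{\pm1}]/(xy-t^n).$$
This ring is regular only if $n=1$, which proves (3).

In (4), the positions of two elements of $\ell$ differ by an element of $\Lambda_X^s\cap\ZZ\theta=0$. So $\ell$ is a torsor under $\pi_0(A_X^s)$.
\end{proof}

In cases (1) and (3), the birational class leaves no choice for $O$. In the other two cases, $O$ can be moved at will by the following sections.

\begin{lemma}\label{gamma}
Let $\tilde D$ be linear. For $t'$ in the finite orbit $\cW t$, let $\theta'\in\Lambda_X$ be its linear part. Then
$$\gamma_D(\xi)=\prod_{t'\in\cW t}\theta'\big(t'(\xi)\big)$$
belongs to $J(k(\fc))$. Its class in the component group at $\tilde D$ is $\theta$ in case (2), and $\theta(-1)$ in case (4). Its class at every prime divisor of $\fc$ other than $D$ is trivial.
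\end{lemma}

\begin{proof}
The product is $\cW$-invariant. Fix any prime divisor of $\fa^*_{X,\bar k}$. The factors for which $t'$ does not vanish along it are units, and we claim that their product has trivial class. This needs proof only at the mirror of a reflection $s'$, which permutes these factors. A pair of interchanged factors is a norm of a unit, and a fixed factor takes values in an $s'$-fixed one-parameter subgroup. Both reduce to elements of $(A_X^{s'})^\circ$.

The remaining factors at $\tilde D$ have $t'=\pm t$. They give $\theta(t)$ in case (2), and $\theta(t)\theta(-t)^{-1}=\theta(-1)$ in case (4).
\end{proof}

\section{Fourier transforms}\label{sec:Fourier}

We can now prove the main result.

\begin{theorem}\label{main}
Let $X_1,X_2$ be models over $k$ satisfying (Q) and (C). Suppose that $T^*X_1$ and $T^*X_2$ are birational over $k$. Then there are a Levi subgroup $L$, an elliptic model $X_L$, and parabolic subgroups $Q_1,Q_2$ with Levi $L$, such that $X_i$ unfolds to $X_L\times^{Q_i}G$. The standard unfolding of $X_2$ may be prescribed.

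For every local field $F\supset k$ there is a $G(F)$-equivariant unitary isomorphism
$$\mathcal F:L^2(X_1)\xrightarrow{\ \sim\ }L^2(X_2).$$
If $Q_1=Q_2$, it can be taken to be a finite composition of fiberwise Euclidean Fourier transforms and their inverses. This is so, in particular, if every split torus centralizing $N_{X_1}$ is central in $G$.
\end{theorem}

\begin{proof}
By Theorem \ref{existence}, choose standard unfoldings $X_{L_i}\times^{Q_i}G$, and put $\cN_i=T^*X_{L_i}$. Let $\phi$ be the birational map, and let $m\in\cN_1'(k)$ be a general point. The group $G(k)$ is transitive on $(L_2\backslash G)(k)$. After conjugating the second unfolding, we may therefore assume that $\phi(m)\in\cN_2'$. Then $\phi$ identifies the two varieties $\cC$, and the two groups $N_X$ coincide. By Proposition \ref{levi}, $L_1=L_2=L$, and $\phi$ restricts to a birational map of Hamiltonian $L$-spaces $\cN_1\dashrightarrow\cN_2$.

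We use $\phi$ to identify the function fields, and we use the same section $\sigma$ on both sides. The objects $\fc$, $\cB$, $J$, $\Pi$ and $\ell$ of section \ref{sec:divisors} are then common to $\cN_1$ and $\cN_2$. For each $D$ we get two $\Gamma$-orbits $O_1,O_2\subset\ell$. They coincide for almost all $D$. If they differ, we are in case (2) or (4) of Proposition \ref{cases}, and both are single points. By Lemma \ref{gamma}, a power of $\gamma_D$ takes $O_1$ to $O_2$ and has no effect at the other divisors.

Translation by an element of $J(k(\fc))$ is an $L$-equivariant birational automorphism that preserves $\mu$. Composing $\phi$ with one, we may assume that $O_1=O_2$ for every $D$. By Lemma \ref{divisors}, the $L$-stable prime divisors of $\cN_1$ and $\cN_2$ now define the same valuations. So do the other prime divisors, since they meet the $L$-stable open set on which $\phi$ is an isomorphism. Both varieties are normal and affine. Hence $\phi$ is an isomorphism $\cN_1\simeq\cN_2$.

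By Lemma \ref{divisors}, the fiber $\pi^{-1}(0)$ contains a unique closed orbit, which is $M_i\backslash L$. So $\phi$ takes the base point of $M_1\backslash L$ to a $k$-point $M_2g$, where $g\in L(\bar k)$ satisfies
$$g^{-1}M_2g=M_1,\qquad g^{-1}f_2g=f_1.$$
The Galois conjugates of $g$ differ from it by elements of $M_2$. Thus conjugation by $g$ takes the second triple and isotropic subspace to ones that are defined over $k$. They describe $X_{L_2}$ at another rational base point, and still satisfy (E1) and (E2). Two triples in $\fl^{M_1}$ that contain $f_1$ are conjugate under $Z_L(M_1)(k)$. So we may assume that the two elliptic models differ only in their isotropic subspaces. Lemma \ref{exchange} now proves the first assertion.

By Proposition \ref{step}, Fourier transforms identify $L^2(X_i)$ with the unitary induction $\Ind_{Q_i(F)}^{G(F)}L^2(X_L)$. The class of a unitary parabolic induction does not depend on the parabolic with given Levi. For irreducible representations this follows from the formula for induced characters, and the general case follows by direct integral decomposition. The last assertion holds because $L=G$ in that case, by Proposition \ref{levi}.
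\end{proof}

Taking $X_1=X_2$, the proof shows that the outcome of unfolding does not depend on the choices made, apart from $Q$ and $I$. We next make the hypothesis of the theorem explicit.

\begin{theorem}\label{classification}
Let $k$ be algebraically closed, and let $X_1,X_2$ be models satisfying (Q) and (C), with $X_1$ untwisted. Then $T^*X_1$ and $T^*X_2$ are birational if and only if their triples $(L_0,N_X,\Theta_X)$ are conjugate under $G$.
\end{theorem}

\begin{proof}
We have seen that the triple is a birational invariant. Suppose that the two triples are equal. Choose standard unfoldings, conjugated so that $\cC_i\subset\cN_i$. By Proposition \ref{levi} they have the same Levi subgroup, so the objects $\cB$, $J$ and $X_\emptyset$ are common to both.

Lagrangian sections $\sigma_1,\sigma_2$ identify both covers $\cC_i\times^{L(X)}L$ birationally with $T^*X_\emptyset$. This gives two birational actions of $W_X$ on $T^*X_\emptyset$. They differ by a cocycle $\delta_w$ with values in $A_X(k(\fa_X^*))$, the quotient of the two functions $c_n$. We will make this cocycle trivial by changing $\sigma_2$.

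At each $\tilde D$, the sets $a(O_1)$ and $a(O_2)$ differ by translation by an element of $\ZZ\theta$. This is clear from Proposition \ref{cases}, except in case (3). There the two reflections $a\mapsto j_i\theta-a$ differ by the order of $\delta_w$ along $\tilde D$, where $w$ is a flip. Since the odd hyperplanes agree, $j_1\equiv j_2$ modulo $2$. So the two sets are both points or both adjacent pairs.

Multiplying $\sigma_2$ by a power of $\theta(t)$ keeps it Lagrangian, shifts the positions at $\tilde D$ by the corresponding multiple of $\theta$, and changes no others. For almost all $\tilde D$ both sets are $\{0\}$. After finitely many such changes, we have $a(O_1)=a(O_2)$ at every $\tilde D$.

For each $i$, the action of $w$ takes the set $a(O_i)$ at $\tilde D$ to the set $a(O_i)$ at $w\tilde D$. So $\delta_w$ has order zero along every divisor, and is a constant element of $A_X$.

Let $s$ be a reflection. At its mirror, choose $\mathcal K$-points $x_i$ that specialize to $O_i$. Viewed as $\mathcal K'$-points of $T^*X_\emptyset$, they are fixed by the respective actions of $s$. They have the same position, so $x_2=x_1\epsilon$ with $\epsilon\in A_X(\cO')$. Hence $\delta_s=(\epsilon/s(\epsilon))^{\pm1}$. Reducing modulo $t$ gives $\delta_s\in(1-s)A_X=\theta(\Gm)$.

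Let $s_1,\dots,s_n$ be simple reflections generating $W_X$. For $b\in A_X$ we have $b/s_j(b)=\theta_j(\alpha_j(b))$, where the characters $\alpha_j$ are linearly independent. So there is one $b$ with $b/s_j(b)=\delta_{s_j}$ for all $j$. The cocycle is then the coboundary of $b$, and a constant translation of $\sigma_2$ makes it trivial. The resulting symplectic identification of $\cC_1$ with $\cC_2$ is $N_X$-equivariant, and the theorem follows from \eqref{genericpart}.
\end{proof}

\begin{example}
In rank one there are no odd hyperplanes, so $(L_0,N_X)$ is a complete invariant. For the Whittaker model, $L_0=1$ and $W_X$ is the full Weyl group. Its functions $c_n$ are regular away from the mirrors, so $\Theta_X=\emptyset$. The variety $\PGL_2\backslash\PGL_2^3$ has the same $L_0$ and $N_X$ as the Whittaker model of $\PGL_2^3$, but it is a different elliptic model. So the third invariant cannot be omitted.
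\end{example}

\begin{remark}
In the language of \cite{BZSV}, we expect $\Theta_X$ to record the symplectic representation of the dual group of $X$ modulo summands of the form $V\oplus V^*$. We neither prove nor use this.
\end{remark}

\begin{corollary}\label{dual}
Let $G$ be split, let $X$ be an untwisted model satisfying (Q) and (C), and let $X^\vee$ be its twist by a Chevalley involution $\iota$. There is a finite extension $k'$ of $k$ such that $L^2(X)\simeq L^2(X^\vee)$ as unitary representations of $G(F)$, for every local field $F\supset k'$.
\end{corollary}

\begin{proof}
Over $\bar k$ we may change $\iota$ by an inner automorphism, so that it inverts a maximal torus of $L(X)$. It then preserves $L(X)$ and $L_0$. It preserves $N_X$ because it acts trivially on the Weyl group, and $\Theta_X$ because it acts by $-1$ on $\fa_X^*$. By Theorem \ref{classification}, $T^*X$ and $T^*X^\vee$ are birational over $\bar k$, hence over a finite extension. Now apply Theorem \ref{main}.
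\end{proof}

Finally we consider unramified vectors. Let $G$ be split and $F$ non-archimedean, with ring of integers $\mathfrak o$ and residue field of order $q$. Put $K=G(\mathfrak o)$, and let $T\subset B$ be a split maximal torus and a Borel subgroup over $\mathfrak o$. We take $\iota$ to preserve $K$ and invert $T$.

\begin{proposition}\label{unramified}
\begin{enumerate}
\item Suppose that $Q_1=Q_2$ in Theorem \ref{main}, and let $\mathcal F$ be the composition of Fourier transforms. There is $\eta\in\mathcal H(G,K)$ such that $\eta\star\mathcal F\Phi\in\cS(X_2)$ for all $\Phi\in\cS(X_1)^K$. Its Satake transform is a finite product $\prod_j(1-q^{-r_j}e^{\lambda_j})$, where the $r_j$ are real and each cocharacter $\lambda_j$ has nonzero image in $\Lambda_{X_1}$.
\item In Corollary \ref{dual}, let $\Phi^0\in L^2(X)^K$ be real-valued. The equivalence can be chosen to send $\Phi^0$ to $\Phi^0$, viewed on $X^\vee$.
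\end{enumerate}
\end{proposition}

\begin{proof}
The $K$-invariants of a smooth representation embed in the $T(\mathfrak o)$-invariants of its normalized Jacquet module, compatibly with the Satake transform \cite[Theorem 7.9]{BuK}. Let $Y$ be a model over $F$. The finitely many $B(F)$-orbits on $Y(F)$ filter the Jacquet module of $\cS(Y)$. The piece for the orbit of $y$ is zero, or is compactly induced from a positive character of the image of $B_y(F)$ in $T(F)$. Its $T(\mathfrak o)$-invariants form a cyclic $\mathbb C[X_*(T)]$-module. The cocharacters of the image of $B_y$ act on it by positive scalars, and they form a lattice of rank at least $\rk G-\rk Y$.

For (1), let $X'$ be the common standard model. By Proposition \ref{step}, $\cS(X')$ embeds in both $\cS(X_i)$, compatibly with $\mathcal F$. The quotient $\cS(X_1)/\cS(X')$ has a finite filtration by spaces $\cS(Y)$ with $\rk Y<\rk X_1$. The kernel of $X_*(T)\to\Lambda_{X_1}$ has rank $\rk G-\rk X_1$. So each piece above is killed by some $1-q^{-r}e^\lambda$ such that no Weyl conjugate of $\lambda$ lies in this kernel. Take the product of all Weyl conjugates of all these factors.

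For (2), the matrix coefficient $\langle g\Phi^0,\Phi^0\rangle$ is real and bi-$K$-invariant. Since $\iota(g)\in Kg^{-1}K$, it is $\iota$-invariant. So the subrepresentations generated by $\Phi^0$ in $L^2(X)$ and $L^2(X^\vee)$ are equivalent, by a map that fixes $\Phi^0$. The filtration shows that $\cS(X)^K$ is finitely generated over $\mathcal H(G,K)$. Hence the part of $L^2(X)$ generated by $K$-fixed vectors has finite multiplicities. The orthogonal complements of the two subrepresentations are therefore equivalent too.
\end{proof}

Part (1) says that the Fourier transform of an unramified test function becomes a test function after division by an $L$-factor of a virtual graded representation of the dual group. Generating functions of $L$-factors are what the inverse Satake transforms of \cite{SaInv} compute.

\section{The case of general linear groups; relation to the classical periods}\label{sec:GL}

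For general linear groups the elliptic models can be listed. Given $n,m\ge1$, let $U_{n,m}\subset\GL_{nm}$ be the unipotent radical of the parabolic subgroup with $m$ blocks of size $n$. Let $\psi$ be the sum of the traces of the blocks just above the diagonal. We embed $\SL_n$ diagonally in the blocks, and consider these models:
\begin{enumerate}
\item the Whittaker model $(U_{1,m},\psi)\backslash\GL_m$;
\item $\SL_n\backslash\GL_n$;
\item the symplectic model $\Sp_{2n}\backslash\GL_{2n}$;
\item the group case $\SL_n\backslash(\GL_n\times\GL_n)$, embedded by $(g,g)$ or $(g,{}^tg^{-1})$;
\item the Shalika model $(\SL_nU_{n,2},\psi)\backslash\GL_{2n}$;
\item the trilinear model $\SL_2\backslash\GL_2^3$;
\item $(\SL_2U_{2,2},\psi)\backslash(\GL_4\times\GL_2)$;
\item the Ginzburg--Rallis model $(\SL_2U_{2,3},\psi)\backslash\GL_6$.
\end{enumerate}

\begin{theorem}\label{GLn}
Let $G$ be a product of split general linear groups, and let $X=(R,\psi)\backslash G$ satisfy (C). Suppose that all characters of $R_{\bar k}$ are defined over $k$. Then $X$ unfolds to $X_L\times^QG$, where $X_L$ is the quotient of a product of models (1)--(8) by a central subtorus of $L$. In particular,
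$$L^2(X)\simeq\Ind_{Q(F)}^{G(F)}L^2(X_L)$$
for every local field $F\supset k$.
\end{theorem}

\begin{proof}
The hypothesis on characters passes to an elementary unfolding. Indeed, over $\bar k$ a character of $R_\chi$ defines a line bundle on $R_\chi\backslash R$. This variety is open in an affine space, so the bundle has a nowhere vanishing section. The section is a unit on the connected group $R$, hence a scalar multiple of a character. So every character of $R_\chi$ extends to $R$.

Take a standard unfolding, with $L=\prod_j\GL(W_j)$. The group $M$ is connected, and its connected center is split, hence central in $L$. By (E1), each $W_j$ is irreducible over $k$ under $M\times\SL_2$. So $W_j=V_j\otimes k^{m_j}$, with $V_j$ irreducible over $k$ under $M$. It follows that $\fl_1=0$, and that the centralizer of $h$ in $L$ is $\prod_j\GL(V_j)^{m_j}$. The group $M$ is spherical in this centralizer, with the same generic Borel stabilizer as the standard model.

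The image of $[M,M]$ in $\SL(V_j)$ is semisimple and spherical. By Kr\"amer's classification \cite{Kr}, the connected subgroups of $\SL_n$ with these properties are, over $\bar k$,
$$\SL_n,\quad\Sp_n,\quad\SO_n\ (n\ge3),\quad\SL_p\times\SL_{n-p}\ (2p\ne n),\quad\Sp_{n-1}\ (n\text{ odd}).$$
The last two are excluded because the constituents of $V_j\otimes\bar k$ have equal dimensions.

A spherical subgroup has at least the dimension of the flag variety, which is $n(n-1)/2$ for each factor $\SL_n$. Apply this to the image of $[M,M]$ in a product of two factors that share a simple ideal of $\mathfrak m_{\bar k}$. The group $\SO_n$ has dimension exactly $n(n-1)/2$, and the count rules out every such pair containing it. Two linked copies of $\Sp_n$ with $n\ge4$ are also ruled out. If $\SL_n$ acts in $s$ factors, then $n^2-1\ge sn(n-1)/2$. So $s\le2$, or $n=2$ and $s=3$.

An orthogonal factor would therefore split off from $M$ modulo the center of $L$. It would give the generic Borel stabilizer a nontrivial finite quotient, contrary to (C). So each simple factor of $M$ is $\Sp_{2n}$ with $s=1$, or $\SL_n$ with $s\le2$, or $\SL_2$ with $s=3$. Here $s$ is the sum of the $m_j$ over those $j$ for which the factor acts nontrivially on $V_j$. The partitions of $s$ give the models (2)--(8), and the $V_j$ of dimension one give (1).
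\end{proof}

The unfoldings of the classical Rankin--Selberg method, such as those in \cite[\S9.5]{SV} and Example \ref{linear}, end in models from this list. Theorem \ref{GLn} shows that under its hypotheses no other ending is possible. For quasi-affine $X$, Theorem \ref{main} shows that the ending depends only on the birational class of $T^*X$. The Plancherel problem for all these varieties is thus reduced to the eight models above, twisted by central characters.

\end{document}
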